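\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\newcommand{\sHom}{\underline{\Hom}}
\newcommand{\sEnd}{\underline{\End}}
\newcommand{\m}{\mathfrak m}
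\newcommand{\n}{\mathfrak n}
\newcommand{\OO}{\mathcal O}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\bar}{\overline}

\begin{document}

\title{Resolutions over Gorenstein orders of tame type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a Gorenstein order of tame Cohen--Macaulay type, we bound the difference
between $\dim\Ext^1(Y,X)$ and $\dim\sHom(X,Y)$ in terms of the stable
endomorphisms of $X$ and $Y$. Outside Krull dimension two, it follows that all
Betti numbers grow at most linearly. In dimension zero, this proves Rickard's
wildness criterion with no hypothesis on cohomology: a self-injective algebra
having a module of complexity at least three is wild. More precisely, simple
modules over a tame self-injective algebra satisfy the optimal bound
$\dim\Ext^n(U,T)\leq n+1$. For complete commutative Gorenstein local algebras
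over an algebraically closed residue field, we deduce that tame type implies
complete intersection of codimension at most two, except for surfaces. If the
field is uncountable, we prove in every dimension that countable type implies
hypersurface.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper shows that tameness alone limits the growth of minimal resolutions
over a Gorenstein order. We use this to solve two problems, one about
self-injective algebras and one about commutative singularities.

In 1990, Rickard \cite{Ri90} stated that a self-injective algebra having a module
of \emph{complexity} at least three is wild. The proof is flawed, as explained by
Farnsteiner \cite{Fa07}, who recovered the statement for finite group schemes.
The criterion has since been proved under finite generation hypotheses on
cohomology, for self-injective algebras \cite{BeSo10, FeWi11} and for finite
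tensor categories \cite{BEPW}. These proofs use support varieties to contradict
Crawley-Boevey's theorem \cite{CB88} that, over a tame algebra, the
Auslander--Reiten translation fixes almost all indecomposable modules of each
dimension. Chen, Chen, Wen and Xia \cite{CCWX} have just proved the converse of
that theorem. The theorem allows finitely many exceptions in each dimension, and
the syzygies of a module with unbounded Betti numbers fall among them. To our
knowledge, the general form of Rickard's criterion has remained open.

In commutative algebra, Herzog \cite{He78} proved that a Gorenstein local ring of
finite Cohen--Macaulay type is a hypersurface. Hypersurfaces of \emph{countable}
type were classified in \cite{BGS87}, which leaves the question of whether
Herzog's theorem extends to countable type. Stone \cite{St14} proved a graded
version in dimension one, and records that the local case is not known. For
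\emph{tame} type, the closest results are the classifications for reduced curve
singularities \cite{DrGr93} and for graded modules on arithmetically
Cohen--Macaulay projective varieties \cite{FaPo21}.

Our approach has a loose parallel in Demonet's algebras of partial triangulations \cite{De16}.
They are shown there to be tame by moving them in a family, using a theorem
\cite{CB95} that rests on counting parameters. For triangulations of closed
surfaces, they are shown to be periodic by matching one half of a resolution with
the dual of the other half. Here we
take tameness as the hypothesis. Duality identifies two terms of a resolution with
an extension space and a morphism space. A count of parameters then forces these
two spaces to have nearly the same dimension.

Here is the content of the paper. Throughout, $k$ is an algebraically closed field
of any characteristic, and $\Lambda$ is a Gorenstein order over
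$k[[x_1,\dots,x_d]]$ with $d\geq0$. For $d=0$, this means a finite-dimensional
self-injective algebra. We write $[X,Y]$ for the dimension of the space of
morphisms from $X$ to $Y$ modulo those that factor through a projective module.

In Section \ref{defect}, we state the inequality from which the growth results
follow.

\begin{theoremi}[Theorem \ref{main}]
Let $\Lambda$ be tame. If $X$ and $Y$ are Cohen--Macaulay modules with $[X,X]$
and $[Y,Y]$ finite, then
$$\bigl|\,\dim\Ext^1_\Lambda(Y,X)-[X,Y]\,\bigr|\leq2\sqrt{[X,X]\,[Y,Y]}.$$
\end{theoremi}

The right-hand side does not change when $X$ is replaced by one of its syzygies.
We exploit this in Section \ref{growth}.

\begin{theoremi}[Theorem \ref{linear}]
If $\Lambda$ is tame and $d\neq2$, then the Betti numbers of every finitely
generated $\Lambda$-module grow at most linearly.
\end{theoremi}

The statement is false for $d=2$. Section \ref{selfinj} treats $d=0$, where the
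constants can be chosen independently of the algebra.

\begin{theoremi}[Theorem \ref{sharp} and Corollary \ref{rickard}]
Let $\Lambda$ be a self-injective algebra of finite or tame representation type,
and let $U$ be a simple module. For all $n\geq0$ and all simple modules $T$,
$$\dim\Ext^n_\Lambda(U,T)\leq n+1\qquad\text{and}\qquad
\sum_{T\text{ simple}}\dim\Ext^n_\Lambda(U,T)\leq2n+2.$$
Consequently, a self-injective algebra having a module of complexity at least
three is wild.
\end{theoremi}

Both bounds are attained, the first one by an algebra of a partial triangulation
(Section \ref{parttri}). Section \ref{commut} concerns commutative rings.

\begin{theoremi}[Theorems \ref{tameci} and \ref{countable}]
Let $A$ be a commutative complete Gorenstein local $k$-algebra with residue
field $k$.
\begin{enumerate}[\rm (1)]
\item If $A$ is tame and $\dim A\neq2$, then $A$ is a complete intersection of
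codimension at most two.
\item If $k$ is uncountable and $A$ has countable Cohen--Macaulay type, then $A$
is a hypersurface.
\end{enumerate}
\end{theoremi}

The singularity need not be isolated, reduced or graded. The longer proofs are
collected in Section \ref{proofs}, and they rely on several classical techniques.
Comparing a quadratic number of parameters with a linear one is the argument
behind Tits forms (see \cite{dlP91}). We bound orbits by Voigt's lemma (see
\cite{Ga75}), and we reduce modulo a system of parameters as in
\cite[Chapter 6]{Yo90}. For surfaces of countable type, we adapt the study of
Picard groups of rational singularities by Artin and Lipman \cite{Ar62, Li69}.
The theorems of \cite{De16} themselves are needed only in Section \ref{parttri}.

\section{Defect of a pair of Cohen--Macaulay modules}\label{defect}

Put $R:=k[[x_1,\dots,x_d]]$, with maximal ideal $\m$. An \emph{order} is an
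$R$-algebra $\Lambda$ that is free of finite rank over $R$. Modules are finitely
generated right modules. A module $X$ is \emph{Cohen--Macaulay} if it is free over
$R$. We denote its rank by $\rk X$, and the category of such modules by
$\CM\Lambda$.

We always assume that $\Lambda$ is \emph{Gorenstein}, that is,
$\Hom_R(\Lambda,R)$ is a projective $\Lambda$-module. Then
$\Ext^i_\Lambda(X,\Lambda)=0$ for $X\in\CM\Lambda$ and $i>0$, and $\CM\Lambda$ is
a Frobenius category. Its stable category is triangulated with suspension
$\Omega^{-1}$, and
$$\Ext^i_\Lambda(X,Y)\cong\sHom(\Omega^iX,Y)\qquad(X,Y\in\CM\Lambda,\ i>0).$$
We put $[X,Y]:=\dim_k\sHom(X,Y)$. Let $\CM_0\Lambda$ consist of the
$X\in\CM\Lambda$ with $[X,X]<\infty$, or equivalently such that a power of $\m$
annihilates $\sEnd(X)$. This class is closed under extensions and under
$\Omega^{\pm1}$, and $[X,Y]$ is finite as soon as $X$ or $Y$ belongs to it. For
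$d=0$, it contains all modules.

\begin{definition}\label{deftame}
A \emph{family with at most one parameter} is a pair $(B,F)$, where $B$ is a
reduced commutative finitely generated $k$-algebra of dimension at most one, and
$F$ is a finitely generated module over $\Lambda\otimes_RB[[x_1,\dots,x_d]]$. Its
\emph{members} are the $\Lambda$-modules $F/F\mathfrak p$, for $\mathfrak p$ a
maximal ideal of $B$.

We call $\Lambda$ \emph{tame} if, for every $r$, there is a set of fewer than
$|k|$ such families whose members include, up to isomorphism, all indecomposable
Cohen--Macaulay modules of rank at most $r$.
\end{definition}

\begin{remark}\label{remtame}
This definition is deliberately wide. It holds if finitely many families suffice
in each rank, so for $d=0$ it includes finite and tame representation type in the
usual sense. If $k$ is uncountable, it also allows countably many families in
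each rank. Hence it then includes orders of \emph{countable type}, which have
only countably many indecomposable Cohen--Macaulay modules up to isomorphism.
Families defined over $\Lambda\otimes_kB$ are covered by extension of scalars.
\end{remark}

\begin{definition}
The \emph{defect} of a pair $X,Y\in\CM_0\Lambda$ is
$$\delta(X,Y):=\dim\Ext^1_\Lambda(Y,X)-[X,Y].$$
\end{definition}

The defect is additive in each variable. Directly from the definition,
\begin{equation}\label{skew}
\delta(Y,\Omega^{-1}X)=-\delta(X,Y).
\end{equation}

\begin{theorem}\label{main}
If $\Lambda$ is tame, then all $X,Y\in\CM_0\Lambda$ satisfy
$$|\delta(X,Y)|\leq2\sqrt{[X,X]\,[Y,Y]}.$$
\end{theorem}

The proof is in Subsection \ref{proofmain}. Extensions $0\to X\to E\to Y\to0$ are
parametrized by $\Ext^1_\Lambda(Y,X)$, and we show that remembering only $E$
loses at most $[X,X]+[Y,Y]+[X,Y]$ parameters.

\begin{example}\label{klein}
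Take $d=0$ and $\Lambda=k[a,b]/(a^2,b^2)$, which is tame. The K\"unneth formula
gives $\dim\Ext^n_\Lambda(k,k)=n+1$. For $j\geq1$, the module $X=\Omega^{-j}k$
satisfies $[X,X]=1$, $\dim\Ext^1_\Lambda(k,X)=j+2$ and $[X,k]=j$. So
$\delta(X,k)=2$, and the constant in Theorem \ref{main} is optimal.
\end{example}

\section{How fast do resolutions grow over a tame order?}\label{growth}

Let $S$ be the direct sum of the simple $\Lambda$-modules, one from each
isomorphism class. The \emph{Betti numbers} of a module $M$ are
$$\beta_n(M):=\dim\Ext^n_\Lambda(M,S).$$
They count the indecomposable summands in the minimal projective resolution
of $M$. The \emph{complexity} of $M$ is the least integer $c\geq0$ with
$\beta_n(M)=O(n^{c-1})$, and it is infinite if there is no such integer.

Every $X\in\CM\Lambda$ has a minimal complete resolution
$$\cdots\to P_1\to P_0\to P_{-1}\to P_{-2}\to\cdots.$$
This is an exact complex of projective modules with radical differentials, in
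which the cokernel of $P_1\to P_0$ is $X$ without its projective summands. Let
$b_j(X)$ be the number of indecomposable summands of $P_j$. Then
$b_j(\Omega X)=b_{j+1}(X)$ for all $j\in\mathbb Z$, and $b_j(X)=\beta_j(X)$ for
$j\geq1$.

Let $G$ be the $d$-th syzygy of $S$ in its minimal projective resolution. The
next statement is the duality step. It is proved in Subsection \ref{proofdual}.

\begin{proposition}\label{dual}
We have $G\in\CM_0\Lambda$, and every $X\in\CM\Lambda$ satisfies
$$[X,G]=b_{-d}(X)\qquad\text{and}\qquad\dim\Ext^1_\Lambda(G,X)=b_{-2}(X).$$
\end{proposition}

\begin{theorem}\label{linear}
Suppose that $\Lambda$ is tame.
\begin{enumerate}[\rm (1)]
\item For $X\in\CM_0\Lambda$ and $j\in\mathbb Z$, we have
$$|b_j(X)-b_{j+2-d}(X)|\leq2\sqrt{[X,X]\,[G,G]}.$$
\item If $d\neq2$, then every $\Lambda$-module has complexity at most two.
\end{enumerate}
\end{theorem}

\begin{proof}
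(1) By Proposition \ref{dual}, the difference is $\delta(\Omega^{j+2}X,G)$. Since
$\Omega$ is an autoequivalence of the stable category, we have
$[\Omega^{j+2}X,\Omega^{j+2}X]=[X,X]$. Now apply Theorem \ref{main}.

(2) By (1), the sequence $b_j(G)$ has bounded increments along each residue class
modulo $|d-2|$. Hence $\beta_n(S)=O(n)$. Betti numbers are subadditive on short
exact sequences, so the same estimate holds for every module of finite length.

If $x\in\m$ is regular on a module $M$, then $x$ annihilates
$\Ext^*_\Lambda(M,S)$, and so $\beta_n(M/Mx)=\beta_n(M)+\beta_{n-1}(M)$. For
$M\in\CM\Lambda$, this gives $\beta_n(M)\leq\beta_n(M/M\m)=O(n)$. Finally, the
$d$-th syzygy of an arbitrary module is Cohen--Macaulay.
\end{proof}

\begin{remark}\label{surface}
The case $d=2$ has to be excluded. Over $\mathbb C$, the completed cone over an
elliptic normal curve is Gorenstein, and it is tame by \cite{Ka89}. If the curve
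has degree at least five, the cone is not a complete intersection. Its residue
field then has infinite complexity, by the theorem of Gulliksen recalled in
Section \ref{commut}.
\end{remark}

\section{Case of self-injective algebras}\label{selfinj}

In this section $d=0$. Applying Theorem \ref{main} to a well-chosen semisimple
module, rather than to $S$, removes all dependence on the algebra.

\begin{theorem}\label{sharp}
Let $\Lambda$ be a self-injective algebra of finite or tame representation type,
and let $n\geq0$.
\begin{enumerate}[\rm (1)]
\item If $U$ and $T$ are simple, then $\dim\Ext^n_\Lambda(U,T)\leq n+1$.
\item If $M$ has length $\ell$, then $\beta_n(M)\leq(2n+2)\ell$.
\end{enumerate}
\end{theorem}

The proof is in Subsection \ref{proofsharp}. By Drozd's theorem \cite{Dr80}, an
algebra that is neither of finite nor of tame type is wild. So we obtain
Rickard's criterion.

\begin{corollary}\label{rickard}
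A finite-dimensional self-injective $k$-algebra having a module of complexity at
least three, possibly infinite, is wild.
\end{corollary}

\begin{corollary}
If an object of a finite tensor category over $k$ has complexity at least three,
then the block of the unit object is wild. In particular, this applies to modules
over a finite-dimensional Hopf algebra.
\end{corollary}

\begin{proof}
The block is the module category of a self-injective algebra. Tensoring a
projective resolution of the unit with an object $M$ gives a projective
resolution of $M$, and it multiplies lengths by a bounded factor. Hence the unit
has complexity at least three, and Corollary \ref{rickard} applies.
\end{proof}

\begin{example}
Let $\Lambda$ be the trivial extension of the path algebra of the four subspace
quiver. It is tame and symmetric, with radical cube zero. Let $U$ be the simple
module at the central vertex, and let $t_n$ be the dimension vector of the top of
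$\Omega^nU$. Write $c$ for the dimension vector of $U$, and $l$ for the sum of
those of the four other simple modules.

Let $C$ be the adjacency matrix of $\widetilde D_4$, so that $Cc=l$ and $Cl=4c$.
We have $t_0=c$, $t_1=l$ and $t_{n+1}=Ct_n-t_{n-1}$. It follows that
$t_{2m}=(2m+1)c$ and $t_{2m+1}=(m+1)l$. Thus $\beta_n(U)=2n+2$ for every odd $n$.
\end{example}

\section{Case of partial triangulations}\label{parttri}

Let $\sigma$ be a partial triangulation of a marked surface, with no arc incident
to the boundary. Its algebra $\Delta_\sigma$ is symmetric and of finite or tame
type \cite[Theorems 4.9 and 7.1]{De16}. So Theorem \ref{sharp} bounds its Betti
numbers independently of the surface, the multiplicities and the coefficients.

Both extremes of growth occur in this class.
\begin{itemize}
\item If $\sigma$ triangulates a surface without boundary, then every
non-projective simple module satisfies $\Omega^4U\cong U$
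\cite[Proposition 7.3]{De16}. The defects $\delta(\Omega^jU,S)=b_{j-2}(U)-b_j(U)$
cancel over a period, and the Betti numbers are bounded.
\item Every Brauer graph algebra is of the form $\Delta_\sigma$ for a sparse
$\sigma$ \cite[Theorem 6.2]{De16}. A single loop at a vertex of multiplicity one
gives the algebra of Example \ref{klein}. There the defects accumulate, and
Theorem \ref{sharp} (1) is an equality for every $n$.
\end{itemize}

\section{Case of commutative rings}\label{commut}

Let $A$ be a commutative complete Gorenstein local $k$-algebra of dimension $d$,
with maximal ideal $\n$ and residue field $k$. We fix a system of parameters,
which makes $A$ a Gorenstein order over $R$. The objects of $\CM A$ are then the
maximal Cohen--Macaulay modules. We call $A$ a \emph{hypersurface} if
$A\cong k[[t_0,\dots,t_d]]/(f)$.

\begin{theorem}\label{tameci}
If $A$ is tame and $d\neq2$, then $A$ is a complete intersection of codimension
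at most two.
\end{theorem}

\begin{proof}
By Theorem \ref{linear}, $\beta_n(k)=O(n)$. Gulliksen proved that a local ring is
a complete intersection if the Betti numbers of its residue field are bounded by
a polynomial (\cite{Gu80}, see also \cite[\S8.1]{Av98}). If the codimension is
$c$, Tate's resolution gives $\sum_n\beta_n(k)t^n=(1+t)^d/(1-t)^c$. Hence
$c\leq2$.
\end{proof}

For surfaces, Theorem \ref{linear} gives no information. The following
substitute is proved in Subsection \ref{proofsurf}.

\begin{proposition}\label{surf}
If $k$ is uncountable, $d=2$ and $A$ has countable type, then $A$ is a
hypersurface.
\end{proposition}

\begin{theorem}\label{countable}
If $k$ is uncountable and $A$ has countable type, then $A$ is a hypersurface.
\end{theorem}

\begin{proof}
By Proposition \ref{surf}, we may assume $d\neq2$. Remark \ref{remtame} and
Theorem \ref{tameci} show that $A$ is a complete intersection of codimension
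$c\leq2$. By \cite{Be07}, every homogeneous algebraic subset of $k^c$ is the
support variety of an $A$-module. Support varieties do not change on passing to
syzygies, so this module can be taken in $\CM A$. If $c=2$, the lines of $k^2$
give uncountably many isomorphism classes in $\CM A$. This is impossible, since
each of them is a finite sum of indecomposable modules.
\end{proof}

For $k=\mathbb C$ and $d\geq1$, the singular hypersurfaces of countable type are
the simple singularities together with $A_\infty$ and $D_\infty$ \cite{BGS87}. By
Theorem \ref{countable}, this is the complete list among all Gorenstein
singularities.

\begin{remark}
Codimension two occurs in Theorem \ref{tameci} for $d=0$ (Example \ref{klein})
and for $d=1$ \cite{DrGr93}. We do not decide whether it occurs for $d\geq3$. We
also do not treat rings of mixed characteristic, or residue fields that are not
algebraically closed.
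\end{remark}

\section{Proofs}\label{proofs}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}

Given an integer $N\geq1$, we put $\bar M:=M/M(x_1^N,\dots,x_d^N)$ for every
module $M$. The algebra $\bar\Lambda$ is finite-dimensional. If $M\in\CM\Lambda$
has rank $r$, then $\bar M$ has dimension $rN^d$. For $d=0$, we have $\bar M=M$.

Let $\Rep_D$ be the affine variety of $\bar\Lambda$-module structures on $k^D$.
The orbits of $\GL_D$ on it are the isomorphism classes. Tameness is used only in
the following lemma.

\begin{lemma}\label{count}
Suppose that $\Lambda$ is tame, and let $r\geq1$ and $D=rN^d$. Let $V$ be an
affine space and $\phi\colon V\to\Rep_D$ a morphism such that:
\begin{itemize}
\item each $\phi(v)$ is isomorphic to $\bar M$ for some $M\in\CM\Lambda$ of
rank $r$;
\item the preimage of each orbit has dimension at most $c$.
\end{itemize}
Then $\dim V\leq c+r$.
\end{lemma}

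\begin{proof}
Take the families of Definition \ref{deftame} for the rank $r$. For each such
family $(B,F)$, the module $\bar F$ is finitely generated over $B$. By generic
freeness, $\Spec B$ is a finite union of locally closed affine subvarieties over
which $\bar F$ is free. After choosing bases, each of these pieces maps to some
$\Rep_{D'}$.

Consider all products $Z$ of at most $r$ pieces whose dimensions $D'$ add up
to $D$. Direct sum defines morphisms $\psi_Z\colon Z\to\Rep_D$. We have
$\dim Z\leq r$, and there are fewer than $|k|$ such products. A Cohen--Macaulay
module of rank $r$ has at most $r$ indecomposable summands. So each $\phi(v)$ is
isomorphic to some $\psi_Z(z)$.

The set
$$W_Z:=\{(v,z)\in V\times Z\mid\phi(v)\cong\psi_Z(z)\}$$
is the projection of a closed subset of $V\times Z\times\GL_D$, so it is
constructible. Its fibres over $Z$ have dimension at most $c$. Hence the closure
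of its image in $V$ has dimension at most $c+r$, and these closures cover $V$.

It remains to recall that fewer than $|k|$ non-zero polynomials on $V$ have a
common non-zero. Indeed, each of them vanishes identically on only finitely many
hyperplanes $t_1=a$. We can therefore choose such a hyperplane on which none of
them vanishes identically, and conclude by induction on $\dim V$. So one of the
closures is all of $V$.
\end{proof}

\begin{lemma}\label{kernel}
Let $0\to X\xrightarrow{i}E\xrightarrow{p}Y\to0$ be exact, with
$X,Y\in\CM_0\Lambda$. The kernel of
$$i_*p^*\colon\Ext^1_\Lambda(Y,X)\to\Ext^1_\Lambda(E,E)$$
has dimension at most $[X,X]+[Y,Y]+[X,Y]$.
\end{lemma}

\begin{proof}
The corresponding triangle of the stable category gives exact sequences
\begin{gather*}
\sHom(X,X)\to\Ext^1_\Lambda(Y,X)\xrightarrow{p^*}\Ext^1_\Lambda(E,X),\\
\sHom(E,Y)\to\Ext^1_\Lambda(E,X)\xrightarrow{i_*}\Ext^1_\Lambda(E,E),\\
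\sHom(Y,Y)\to\sHom(E,Y)\to\sHom(X,Y).
\end{gather*}
Thus $\dim\ker p^*\leq[X,X]$ and $\dim\ker i_*\leq[E,Y]\leq[Y,Y]+[X,Y]$.
\end{proof}

\begin{lemma}\label{reduce}
Given $X,Y\in\CM_0\Lambda$, the integer $N$ can be chosen with the following
property. For every extension $E$ of $Y$ by $X$, an exact sequence
$0\to E\to F\to E\to0$ splits as soon as $0\to\bar E\to\bar F\to\bar E\to0$
splits.
\end{lemma}

\begin{proof}
Choose $N_0\geq1$ such that $\m^{N_0}$ annihilates $\sEnd(X\oplus Y)$, and put
$N:=2N_0$. For every module $L$, the ideal $\m^{N_0}$ annihilates
$\Ext^1_\Lambda(X,L)$ and $\Ext^1_\Lambda(Y,L)$. So $\m^N$ annihilates
$\Ext^1_\Lambda(E,L)$. If $x_j^N$ is regular on $L$, the map
$$\Ext^1_\Lambda(E,L)\to\Ext^1_\Lambda(E,L/Lx_j^N)$$
is therefore injective. The sequence $x_1^N,\dots,x_d^N$ is regular on $E$, so
the projection $\pi\colon E\to\bar E$ induces an injection
$\pi_*\colon\Ext^1_\Lambda(E,E)\to\Ext^1_\Lambda(E,\bar E)$.

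Let $\zeta$ and $\bar\zeta$ be the classes of the two sequences. The second
sequence is exact because $E$ is free over $R$. Reduction is a morphism of
extensions, so $\pi_*\zeta=\pi^*\bar\zeta$. Hence $\bar\zeta=0$ implies
$\zeta=0$.
\end{proof}

\begin{lemma}\label{rough}
If $\Lambda$ is tame and $X,Y\in\CM_0\Lambda$, then
$$\delta(X,Y)\leq[X,X]+[Y,Y]+\rk X+\rk Y.$$
\end{lemma}

\begin{proof}
We may assume that $r:=\rk X+\rk Y$ is positive. Take $N$ as in Lemma
\ref{reduce}, and put $D:=rN^d$ and $V:=\Ext^1_\Lambda(Y,X)$.

Since $Y$ is free over $R$, each class in $V$ is represented by a cocycle. This
is an $R$-bilinear map $z\colon Y\times\Lambda\to X$ with
$z(w,aa')=z(w,a)a'+z(wa,a')$. Choose representatives $z_\xi$ that depend
$k$-linearly on $\xi\in V$. The middle term $E_\xi$ of $\xi$ is the $R$-module
$X\oplus Y$ with the action
$$(u,w)a=(ua+z_\xi(w,a),\,wa).$$
After fixing a basis of $\bar X\oplus\bar Y$, we get a morphism
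$\phi\colon V\to\Rep_D$, $\xi\mapsto\bar{E_\xi}$. Its coordinates are affine
linear functions.

Let $O$ be an orbit that meets the image of $\phi$, and give the locally closed
set $P:=\phi^{-1}(O)$ its reduced structure. Take $\xi\in P$ and a tangent vector
$\eta\in T_\xi P\subset V$. Write $E:=E_\xi$, with maps $i$ and $p$ as in Lemma
\ref{kernel}. The vector $d\phi_\xi(\eta)$ is the reduction of the cocycle
$$(e,a)\mapsto i\,z_\eta(pe,a),$$
and this cocycle represents $i_*p^*\eta\in\Ext^1_\Lambda(E,E)$.

Moreover, $d\phi_\xi(\eta)$ is tangent to $O$. The tangent space of $O$ at
$\bar E$ consists of the coboundaries: it contains them, and both spaces have
dimension $D^2-\dim\End_\Lambda(\bar E)$. So the reduction of $i_*p^*\eta$
splits, and Lemma \ref{reduce} gives $i_*p^*\eta=0$.

By Lemma \ref{kernel}, all tangent spaces of $P$ have dimension at most
$$c:=[X,X]+[Y,Y]+[X,Y].$$
Hence $\dim P\leq c$. Lemma \ref{count} now gives $\dim V\leq c+r$, which is the
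required inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $a$, $b$, $t$ be positive integers. Lemma \ref{rough}, applied to $X^{at}$
and $Y^{bt}$, reads
$$t^2ab\,\delta(X,Y)\leq t^2\bigl(a^2[X,X]+b^2[Y,Y]\bigr)+t(a\rk X+b\rk Y).$$
Dividing by $t^2ab$ and letting $t$ tend to infinity, we get
$$\delta(X,Y)\leq\frac ab[X,X]+\frac ba[Y,Y].$$
The infimum of the right-hand side over $a$ and $b$ is $2\sqrt{[X,X]\,[Y,Y]}$. By
\eqref{skew}, the same argument for the pair $(Y,\Omega^{-1}X)$ bounds
$-\delta(X,Y)$ by the same number.
\end{proof}

\subsection{Proof of Proposition \ref{dual}}\label{proofdual}

The ring $R$ has global dimension $d$, so $G$ is free over $R$. The ideal $\m$
annihilates $S$, and therefore also
$$\sEnd(G)\cong\Ext^1_\Lambda(G,\Omega G)\cong\Ext^{d+1}_\Lambda(S,\Omega G).$$
Hence $G\in\CM_0\Lambda$.

Put $X':=\Omega^{-d-1}X$. Since $\Ext^i_\Lambda(X',\Lambda)=0$ for $i>0$, we can
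shift dimensions along the resolution of $S$. This gives
$$\sHom(X,G)\cong\Ext^{d+1}_\Lambda(X',G)\cong\Ext^1_\Lambda(X',S).$$
The last space has dimension $b_1(X')=b_{-d}(X)$.

For the second formula, we may assume that $X$ has no projective summand. The
functor $(-)^\vee:=\mathbf R\!\Hom_R(-,R)$ is a duality between the bounded
derived categories of right and of left $\Lambda$-modules. It sends
Cohen--Macaulay modules to Cohen--Macaulay modules and, as $\Lambda$ is
Gorenstein, projective modules to projective modules. We also have
$S^\vee\cong S'[-d]$, where $S':=\Hom_k(S,k)$ is the sum of the simple left
modules. Hence
$$\Ext^1_\Lambda(G,X)\cong\Ext^{d+1}_\Lambda(S,X)
\cong\Ext^1_{\Lambda^{\mathrm{op}}}(X^\vee,S').$$
Let $P_\bullet$ be the minimal complete resolution of $X$. A duality preserves
radical morphisms, so
$$\cdots\to P_{-2}^\vee\to P_{-1}^\vee\to X^\vee\to0$$
is a minimal projective resolution. The last extension space thus has dimension
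$b_{-2}(X)$. \qed

\subsection{Proof of Theorem \ref{sharp}}\label{proofsharp}

A simple projective module is also injective, so it forms a block on its own. We
may therefore assume that there is none. Fix a simple module $U$ with minimal
projective resolution $P_\bullet$. For $T$ simple, put
$e_n(T):=\dim\Ext^n_\Lambda(U,T)$, which is the multiplicity of the projective
cover of $T$ in $P_n$. Let $T^+$ be the top of the injective envelope of $T$. The
map $T\mapsto T^+$ permutes the simple modules.

Fix $n\geq0$ and put $X:=\Omega^{n+2}U$. Then $[X,X]=[U,U]=1$ and
$[X,T]=e_{n+2}(T)$. The minimal injective resolution of $X$ begins with
$0\to X\to P_{n+1}\to P_n$, so $\dim\Ext^1_\Lambda(T,X)=e_n(T^+)$. Thus
$$c_T:=e_{n+2}(T)-e_n(T^+)=-\delta(X,T).$$
Put
$$m_T:=\max(c_T,0),\qquad Y:=\bigoplus_TT^{m_T},\qquad s:=\sum_Tm_T^2.$$
Then $[Y,Y]=s$ and $\delta(X,Y)=-s$. Theorem \ref{main} gives $s\leq2\sqrt s$,
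that is, $s\leq4$. So $c_T\leq2$ for each $T$, and $\sum_Tc_T\leq s\leq4$. In
other words,
\begin{equation}\label{step}
e_{n+2}(T)\leq e_n(T^+)+2\qquad\text{and}\qquad\beta_{n+2}(U)\leq\beta_n(U)+4.
\end{equation}

We have $e_0(T)\leq1$ and $\beta_0(U)=1$. The quotient of $\Lambda$ by the square
of its radical is not wild, so its separated quiver is a union of Dynkin and
Euclidean diagrams (see \cite[Section X.2]{ARS95}). In such a diagram, no edge
has multiplicity greater than two and no vertex has valency greater than four.
Hence $e_1(T)\leq2$ and $\beta_1(U)\leq4$.

Induction with \eqref{step} now gives $e_n(T)\leq n+1$ and $\beta_n(U)\leq2n+2$.
The bound for a module of length $\ell$ follows by subadditivity. \qed

\subsection{Proof of Proposition \ref{surf}}\label{proofsurf}

Huneke and Leuschke \cite{HuLe03} proved that a complete Cohen--Macaulay local
ring of countable type has a singular locus of dimension at most one. So $A$ is
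generically reduced. Being Cohen--Macaulay, it is reduced.

As $k$ is infinite, $\n$ has a reduction $(x,y)$, and $x,y$ is a regular
sequence. The blow-up of $\n$ is covered by the two charts $\Spec A[\n/x]$ and
$\Spec A[\n/y]$. Replace $A[\n/x]$ by its integral closure in $A_x$, and
$A[\n/y]$ by its integral closure in $A_y$. These extensions are finite, because
$A$ is reduced and excellent. The new charts glue to a reduced scheme $Z$, which
is proper over $A$ and has a closed fibre of dimension at most one. The
complement of this fibre is dense in $Z$, and it is identified with the punctured
spectrum $Z^\circ:=\Spec A\setminus\{\n\}$.

\smallskip
(a) \emph{The group $\Pic Z^\circ$ is countable.} A line bundle on $Z^\circ$ is
the restriction of a finitely generated $A$-module. The double dual of this
module has the same restriction. It is a second syzygy, so it belongs to $\CM A$,
which has only countably many isomorphism classes.

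\smallskip
(b) \emph{The group $\Pic Z$ is countable.} A line bundle that is trivial on
$Z^\circ$ comes from a Cartier divisor whose local equations are units on
$Z^\circ$. By (a), it suffices to show that the group of these divisors is
countable.

Pull such a divisor back to the normalization of $Z$, and record its
multiplicities along the finitely many prime divisors lying over $\n$. This
defines a homomorphism to a free abelian group of finite rank. Suppose that all
the multiplicities vanish, and let $f$ be a local equation. Then $f$ and $f^{-1}$
are regular on the normalization, so they are integral over $\OO_Z$. They are
also regular on $Z^\circ$. By the construction of $Z$, they belong to $\OO_Z$, so
the divisor is zero. Hence the homomorphism is injective.

\smallskip
(c) \emph{We have $H^1(Z,\OO_Z)=0$.} Put $Z_n:=Z\times_A\Spec A/\n^n$. This is a
proper $k$-scheme of dimension at most one, so $H^2$ vanishes on its coherent
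sheaves. Therefore each map $\Pic Z_{n+1}\to\Pic Z_n$ is surjective. By
Grothendieck's existence theorem, $\Pic Z\to\Pic Z_n$ is surjective too, and
$\Pic Z_n$ is countable by (b).

The Picard scheme of a proper $k$-scheme with $H^2(\OO)=0$ is smooth of dimension
$\dim H^1(\OO)$ \cite[\S8.2 and \S8.4]{BLR90}. For $Z_n$, its group of $k$-points
is $\Pic Z_n$. Since $k$ is uncountable, we get $H^1(Z_n,\OO_{Z_n})=0$ for
all $n$. The theorem on formal functions gives (c).

\smallskip
(d) \emph{We have $\n^2\subset(x,y)$.} Let $a,b\in\n$. The function $(a/x)(b/y)$
is regular on the intersection of the two affine charts of $Z$. By (c), it is the
sum of an element of $A_x$ and an element of $A_y$. Clearing denominators, we get
$$ab\,(xy)^{s-1}\in(x^s,y^s)$$
for some $s\geq1$. As $x,y$ is a regular sequence, this implies $ab\in(x,y)$.

\smallskip
By (d), the maximal ideal of the artinian Gorenstein ring $A/(x,y)$ is contained
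in its socle, so it is principal. Thus $\n$ is generated by three elements, and
$A\cong k[[t_0,t_1,t_2]]/I$. Since $A$ is Cohen--Macaulay of dimension two, the
ideal $I$ is unmixed of height one. Hence it is principal. \qed

\end{document}
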